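\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Nm}{\mathrm{Nm}\,}
\newcommand{\disc}{\mathrm{disc}\,}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\q}{\mathfrak q}\newcommand{\dd}{\mathfrak d}
\newcommand{\bb}{\mathfrak b}\newcommand{\fl}{\mathfrak l}
\newcommand{\LL}{\mathscr L}\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}\newcommand{\one}{\mathbf 1}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

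\title{\bfseries The Poonen--Rains distribution in a family with varying $2$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $g\ge3$, we determine the distribution of the $2$-Selmer groups of the Jacobians of the genus $g$ curves $y^2=(x-a_1)(x-a_2)(x-a_3)(x-a_4)f(x)$, ordered by height. Modulo rational torsion, it is the distribution predicted by Poonen and Rains. This family dominates the hyperelliptic moduli space and has no twisting parameter, and its $2$-torsion field is an $S_{2g-3}$-extension that varies with the curve.

The residue symbols between the largest bad primes are not known to be equidistributed. We prove that they cannot bias the Selmer rank, using that each of them depends on at most three of the four $a_i$.
\end{abstract}

\section{Introduction}
\subsection{Selmer groups in families of hyperelliptic curves}
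Given a monic separable $F\in\Z[x]$ of degree $2g+1$, take $J_F$ to be the Jacobian of $y^2=F(x)$. Define the height of a monic polynomial by
\[h(x^n+c_1x^{n-1}+\dots+c_n)=\max_i|c_i|^{1/i}.\]
Poonen and Rains \cite{PR} predict that $\dim\Sel_2J_F=r$ with probability
\[\pi(r)=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^r\frac{2}{2^j-1}.\]
Their model also applies to subfamilies, once the Selmer elements present throughout the subfamily are removed. The geometry of numbers gives the first moment of $\#\Sel_2J_F$ \cite{BS,BG} and, for $g=1$, an upper bound for the second \cite{BSS}.

The whole distribution is known in many families of twists, by work of Heath-Brown \cite{HB2}, Swinnerton-Dyer \cite{SD}, Kane \cite{Kane}, Klagsbrun--Mazur--Rubin \cite{KMR} and Smith \cite{Sm}; see \cite{PT,BFM} for recent cases. These proofs use two features of twisting: the Galois module $J[2]$ is fixed, and the bad primes can be changed one at a time. A general geometric family has neither feature. The following results dispense with the second.

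\begin{example}[Yu \cite{Yu}]
The $2$-Selmer groups of the curves $y^2=x(x-a)(x-b)$ have bounded average size.
\end{example}

\begin{example}[Koymans--Smith \cite{KS}]
In a geometric family of abelian varieties with constant $\ell$-torsion, each $\ell$-Selmer moment has the order of magnitude predicted by Tamagawa ratios. Koymans and Smith conjecture that this remains true for nonconstant torsion. Their proof, which builds on \cite{KPS}, discards the largest bad primes. This changes each Selmer rank by a bounded amount, so the method does not determine a distribution.
\end{example}

\subsection{Results}
We find the exact distribution in a family that has neither feature. Fix $g\ge3$ and put $n=2g-3$. For $a\in\Z^4$ and a monic $f\in\Z[x]$ of degree $n$, take $J_{a,f}$ to be the Jacobian of
\[C_{a,f}:\quad y^2=F(x):=(x-a_1)(x-a_2)(x-a_3)(x-a_4)f(x).\]
We omit the density zero set where $F$ is inseparable. If $f$ is irreducible, then $J_{a,f}(\Q)[2]\cong\F_2^4$.

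\begin{theorem}\label{t1}
Fix $g\ge3$, $\lambda>0$ and $r\ge0$. Among the pairs $(a,f)$ with $\max|a_i|\le H$ and $h(f)\le H^\lambda$, the proportion with
\[\dim\Sel_2J_{a,f}=4+r\]
tends to $\pi(r)$ as $H\to\infty$.
\end{theorem}

The case $\lambda=1$ is the natural ordering, in which all roots of $F$ have size $O(H)$. As far as we know, Theorem \ref{t1} is the first determination of a Selmer distribution over $\Q$ in a geometric family with nonconstant torsion module and no twisting parameter. It follows from a stronger statement about individual $f$.

\begin{theorem}\label{t2}
Fix $g,\lambda,r$ as above and $\delta>0$. For all but a proportion $o(1)$ of the $f$ with $h(f)\le H^\lambda$, we have
\begin{equation}\label{eMain}
\left|\frac{\#\{a\in\Z^4:\max|a_i|\le H,\ \dim\Sel_2J_{a,f}=4+r\}}{(2H)^4}-\pi(r)\right|<\delta.
\end{equation}
\end{theorem}

So the Selmer rank is asymptotically independent of $f$, and in particular of the class group of $\Q[x]/(f)$, whose own distribution is unknown.

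\begin{corollary}\label{cor}
In the family of Theorem \ref{t1}, at least $62.9\%$ of the Jacobians have rank at most one. At least $20.9\%$ of the curves have a Jacobian of rank zero and exactly five rational points.
\end{corollary}

Theorem \ref{t1} shows that the ratio of the Selmer size to the Tamagawa bound is bounded in probability, as \cite[Conjecture 2]{KS} predicts. We do not bound its moments. Our method also needs the four marked roots, so it does not reach the family of all $F$.

\subsection{The method}
Fix $f$, and view $a_1,\dots,a_4$ as the vertices of a tetrahedron. The primes dividing $f(a_i)$ sit at the vertices, and those dividing $a_i-a_j$ sit on the edges. Descent presents the Selmer group as the kernel of a matrix of residue symbols between these primes. Two kinds of entries are out of reach: those involving the large prime factors of $f(a_i)$, and those between large primes on adjacent edges.

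Entries of the first kind depend on at most two variables, and we condition on them. We prove that the symbols between adjacent edges remain equidistributed after this conditioning, provided one of the two primes is not large. This leaves boundedly many unknown entries on each face. Four applications of the Cauchy--Schwarz inequality remove them, and what remains is a question about random alternating matrices. The parity of the Selmer rank is a sum of contributions from the faces, so it needs a separate character sum estimate.

This use of Cauchy--Schwarz comes from multiparty communication complexity \cite{BNS} and hypergraph regularity \cite{Go}. The relaxed and strict Selmer groups are as in \cite{MR,KMR}, the moment expansions follow \cite{HB2}, and gaps between prime factors were exploited in \cite{Sm17}. The Jacobi symbol governing parity appears in Helfgott's work \cite{He} on root numbers. We treat it by the $q$-analogue of van der Corput's method, as in \cite{GR}.

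\subsection{Overview of the paper}
Section \ref{sDescent} reduces Theorem \ref{t2} to Theorem \ref{tMain}, which concerns one polynomial $f$ satisfying explicit hypotheses. Section \ref{sLinear} describes the Selmer rank as the corank of a bilinear form. The three main estimates are proved in Sections \ref{sStrict}, \ref{sChar} and \ref{sMatrix}, and are combined in Section \ref{sProof}.

Throughout, $I=\Z\cap[-H,H]$ and $N=\log\log H$, and probabilities refer to a uniform $a\in I^4$ unless stated otherwise. We write $X\lesssim X'$ for $|X|\le\exp(O(N^2))X'$. At an odd prime $\q$, the symbol $\leg\gamma\q$ is $0$ if $\gamma$ has odd valuation, and otherwise is $\pm1$ according as $\gamma$ is a local square or not. In the latter case $[\gamma/\q]\in\F_2$ is its additive version.

\section{Descent and admissible polynomials}\label{sDescent}
\subsection{Local conditions}
Take $K=\Q[x]/(f)=\Q[\theta]$, $L=\Q[x]/(F)=\Q^4\times K$ and $J=J_{a,f}$. Then $H^1(\Q,J[2])$ is the group of classes
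\[\xi=(x_1,x_2,x_3,x_4,\alpha)\in L^\times/L^{\times2}\]
of square norm, and similarly over each $\Q_v$. The Selmer group consists of the classes lying in the local image $\LL_v$ for every $v$. The group $\LL_v$ is generated by the norms of the elements $x_0-x$, where $(x_0,y_0)$ is a point with $y_0\neq0$ over a finite extension of $\Q_v$. We use three standard facts.
\begin{enumerate}
\item[(D1)] If $F$ has $m$ irreducible factors over $\Q_p$, then $\#\LL_p=2^{m-1}|2|_p^{-g}$. If $p$ is odd and $p^2\nmid\disc F$, then $\LL_p$ consists of the classes with all valuations even \cite[\S4]{St}.
\item[(D2)] The group $\LL_v$ is its own annihilator under the local Tate pairing. So is the unramified subgroup at an odd prime unramified in $L$.
\item[(D3)] For $\xi\in\LL_v$, the quadratic form $Q_\xi(w)=\mathrm{Tr}(\xi w^2/F'(x))$ on $L\otimes\Q_v$ is split \cite[\S\S4--5]{BG}.
\end{enumerate}

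\begin{lemma}\label{lConst}
Given $p$ and $m$, there is $k$ such that, whenever $v_p(\disc F)\le m$, the group $\LL_p$ depends only on $f$ and $a\bmod p^k$. The group $\LL_\infty$ depends only on $f$ and the ordering of the real roots of $F$.
\end{lemma}
\begin{proof}
Choose finitely many points giving generators of $\LL_p$. Their $x$-coordinates still give points after a small change of $(a,f)$. Krasner's lemma identifies the old and new algebras, and under this identification neither the generators nor $\#\LL_p$ change. So $\LL_p$ is locally constant on the compact set $\{v_p(\disc F)\le m\}\subset\Z_p^{4+n}$. The real case is clear from the generators.
\end{proof}

\begin{lemma}\label{lNode}
Let $p$ be odd. Suppose $F=(x-r_1)(x-r_2)F_1$ over $\Z_p$, where $k=v_p(r_1-r_2)\ge1$, $F_1$ is separable modulo $p$, and $F_1(r_1)$ is a unit. Take $\LL_p^+$ to be the group of square norm classes with even valuation at every factor of $F_1$. Writing $\xi_1,\xi_2$ for the components at $r_1,r_2$, define maps $\LL_p^+\to\F_2$ by
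\[t=v_p(\xi_1)=v_p(\xi_2),\qquad u=[\xi_1\xi_2F_1(r_1)^t/p].\]
Then $\LL_p=\ker t$ if $k$ is even and $F_1(r_1)$ is a nonsquare, and $\LL_p=\ker u$ otherwise.
\end{lemma}
\begin{proof}
Both kernels have the order given in (D1), so it suffices to check that each generator lies in the stated kernel. Take a point $(x_0,y_0)$ over an extension with ramification index $e$ and residue degree $d$. If $x_0$ is not integral, its valuation is even. If it is integral, it is congruent to at most one root of $F_1$, and then to no other root of $F$. As $F(x_0)$ is a square, the generator lies in $\LL_p^+$ in either case.

If $x_0\not\equiv r_1$, then $x_0-r_1$ has even valuation and $(x_0-r_1)/(x_0-r_2)$ is a square, so $t=u=0$. If $x_0\equiv r_1$, then $(x_0-r_1)(x_0-r_2)F_1(r_1)$ is a square, so $u=(ed+t)[F_1(r_1)/p]$. It remains to show that $t=ked$ when $F_1(r_1)$ is a nonsquare. If $d$ is even, both sides vanish. If $d$ is odd, then $(x_0-r_1)/(x_0-r_2)$ is a nonsquare of even valuation. So the smaller of the valuations of the $x_0-r_i$ is $ke$, and both have this parity.
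\end{proof}

\subsection{A theorem for individual polynomials}
\begin{mydef}\label{dAdm}
Let $R\ge2$. We call a monic $f$ of degree $n$ and height at most $H^\lambda$ \emph{$R$-admissible} if the following hold.
\begin{enumerate}
\item[(1)] The Galois group of $f$ is $S_n$.
\item[(2)] We have $v_p(\disc f)\le1$ for $p>R$, $v_p(\disc f)\le R$ for $p\le R$, and $\sum_{p\mid\disc f}(\log p)/p\le R$.
\item[(3)] We have $\dim\mathrm{Cl}(K)/2\le R$.
\item[(4)] Suppose the primes at which $\gamma\in K^\times$ has odd valuation have product of norm at most $H^{(R+5)n^2(1+\lambda)}$. Then, for all $X\ge\exp(N^2)$,
\[\bigg|\sum_{\substack{\Nm\q\le X\\ \deg\q=1}}\leg\gamma\q-\Sigma_\gamma(X)\bigg|\le X\exp\big(-(\log X)^{2/5}\big).\]
Here $\Sigma_\gamma(X)=\sum_{q\le X}\leg dq$ if $\gamma\in dK^{\times2}$ with $d\in\Q^\times$, and $\Sigma_\gamma=0$ if there is no such $d$. The sums are over odd primes.
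\end{enumerate}
\end{mydef}

\begin{theorem}\label{tMain}
Fix $g,\lambda,r,\delta$ and $R$. If $H$ is sufficiently large, then \eqref{eMain} holds for every $R$-admissible $f$.
\end{theorem}

Theorems \ref{t1} and \ref{t2} follow at once from this and the next result.

\begin{proposition}
Given $\delta>0$, there is $R$ such that, for large $H$, a proportion at least $1-\delta$ of the $f$ of height at most $H^\lambda$ are $R$-admissible.
\end{proposition}
\begin{proof}
Put $Z=H^\lambda$, so there are $\asymp Z^{n(n+1)/2}$ polynomials. Condition (1) holds for almost all of them by Hilbert's irreducibility theorem.

The proportion with $p^2\mid\disc f$ is $O(p^{-2})$ for each $p\le Z^{1/2}$, and the proportion for which this happens for some $p>Z^{1/2}$ is $o(1)$ by \cite[Theorem 1.5]{BSW}. For each fixed $p$, the proportion with $v_p(\disc f)>R$ tends to zero with $1/R$. The sum in (2) has bounded mean. This handles (2).

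The classes in $K^\times/K^{\times2}$ with all valuations even surject onto $\mathrm{Cl}(K)[2]$. Those that are also trivial above $2$, $\infty$ and the $p$ with $p^2\mid\disc f$ lie in $\Sel_2J_f$, by (D1) for $y^2=f(x)$. Given (2), we get $\dim\mathrm{Cl}(K)[2]\le\dim\Sel_2J_f+O(1)$. By \cite[Theorem 1.1]{BG}, the mean of $\#\Sel_2J_f$ over minimal models of trace zero tends to $3$. Summing over scalings, it is bounded over all integral models of trace zero. The substitution $x\mapsto n^2x+nc_1$ sends our polynomials to such models of height $O(Z)$, with fibers of size $O(Z)$. So $\#\Sel_2J_f$ has bounded mean, which gives (3) after enlarging $R$.

For (4) we use the following consequence of \cite[Theorem 1.9]{LOS}. Given $d$ and small $\epsilon>0$, there are $c,C>0$ such that, for all but $O(\Delta^{2\epsilon})$ Galois fields of degree at most $d$ and discriminant at most $\Delta$, every nontrivial faithful irreducible character $\chi$ satisfies $|\sum_{q\le X}\chi(q)|\le X\exp(-c\sqrt{\log X})$ for all $X\ge(\log\Delta)^C$.

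Induce the character of $K(\sqrt\gamma)/K$ to $\Q$. By Mackey's formula, the result is irreducible unless $\gamma(\theta_1)\gamma(\theta_2)$ is a square in the field generated by two roots $\theta_1,\theta_2$ of $f$. In that case, taking the norm to $\Q(\theta_1)$ shows that $\gamma^{n-2}\Nm\gamma$ is a square. As $n$ is odd, $\gamma\in dK^{\times2}$ for a rational $d$, and the induced representation is $\chi_d\oplus(\chi_d\otimes\mathrm{std})$. In both cases the difference in (4) is, up to $O(\log H)$, a sum of an irreducible character whose field contains $K$, has bounded degree, and has discriminant $H^{O(1)}$.

Taking $\epsilon$ small, (4) can therefore fail only for $O(Z^{1/2})$ fields $K$. Distinct algebraic integers differ by at least $1$ in some embedding, so each $K$ contains $O(Z^n)$ integers with all conjugates $O(Z)$. This accounts for $O(Z^{n+1/2})$ polynomials, which is negligible as $n\ge3$.
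\end{proof}

\section{Linearizing the Selmer group}\label{sLinear}
From now on $f$ is $R$-admissible. All estimates are uniform in $f$, but may depend on $g,\lambda,r,\delta,R$ and the constants chosen in this section.

\subsection{The prime factors}
By Minkowski's bound, there is a set $\T$ of at most $R$ primes of $K$, of norm at most $|\disc f|^{1/2}$, generating $\mathrm{Cl}(K)/2$. Put $D=|\disc f|\prod_{\q\in\T}\Nm\q$, and fix a large constant $z\ge R$. Take $S_i$ to be the set of primes of $K$ dividing $a_i-\theta$ and lying over a prime $q>z$ with $q\nmid D$. These have degree one and lie over distinct rational primes. We compare them by their norms. Call a prime \emph{middle} if its norm lies in $(P_*,H^{1/N^2}]$, where $P_*=\exp(N^{20})$.

\begin{mydef}
We call $a$ \emph{generic} if no prime $p>z$ divides two of the eleven numbers $D$, $f(a_i)$, $a_i-a_j$, no $a_i-a_j$ is divisible by the square of such a prime, and all $f(a_i)$ and $a_i-a_j$ have valuation at most $z$ at each $p\le z$.

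Call a set of primes \emph{typical} if the number of its middle primes is within $N^{2/3}$ of $N$ and it has at most $(\log N)^2$ other members. We call $a$ typical if each $S_i$ and the set of prime divisors of each $a_i-a_j$ is typical, and no $f(a_i)$ is divisible by the square of a middle prime.
\end{mydef}

\begin{lemma}\label{lTyp}
The probability that $a$ is not generic is $O(1/\log z)+o(1)$, with implied constant independent of $z$. The probability that $a$ is not typical is $o(1)$.
\end{lemma}
\begin{proof}
Of any two of the eleven numbers, one involves a variable that the other does not. Fix the other number $m$. A common prime $p>z$ then has probability $\ll\sum_{p\mid m,\,p>z}(1/p+1/H)$. This has mean $O(1/z)+o(1)$ if $m\ne D$, and is $O(1/\log z)+o(1)$ for $m=D$ by (2). The other conditions for genericity are routine, since $p^k\mid f(a_i)$ has density at most $np^{-k/n}$.

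By (4) with $\gamma=1$, the sum of $1/\Nm\q$ over middle primes of degree one is $N+O(\log N)$. Tur\'an's variance estimate now controls the middle primes. The number of other primes has mean $O(\log N)$, and a repeated middle prime has probability $O(1/P_*)$.
\end{proof}

Put $\eta=10^{-5}$. We say $a$ has a \emph{gap at $X$} if, for each $i<j$, the part of $|a_i-a_j|$ composed of primes at most $X$ is at most $X^\eta$.

\begin{lemma}\label{lGap}
Given $\epsilon>0$, there is a finite set $\mathcal N\subset(0,1)$ with the following property. For $X=H$ and for $X=\exp(N^4)$, the probability that $a$ is generic and has no gap at any $X^\nu$ with $\nu\in\mathcal N$ is at most $\epsilon+o(1)$.
\end{lemma}
\begin{proof}
A prime $p$ divides $\Pi=\prod_{i<j}(a_i-a_j)$ with density $6/p+O(p^{-2})$. By the fundamental lemma of the sieve, in the form of Kubilius's model \cite[Chapter 3]{El}, there is $\nu_0>0$ such that these events for $p\le H^{\nu_0}$ are independent up to an error $\epsilon/4+o(1)$ in total variation. We work in the independent model.

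Put $\kappa=\eta\epsilon/100$ and $\nu_j=\nu_0\kappa^j$. The events that $\Pi$ has no prime factor in $(X^{\nu_{j+1}},X^{\nu_j}]$ are independent, each with probability $\kappa^6+o(1)$. So one of boundedly many of them occurs with probability at least $1-\epsilon/4$. Condition on the least such $j$. The logarithm of the product of the primes $p\le X^{\nu_{j+1}}$ dividing $\Pi$ has mean at most $7\kappa\nu_j\log X$. It exceeds $\frac12\eta\nu_j\log X$ with probability less than $\epsilon/4$, and otherwise a generic $a$ has a gap at $X^{\nu_j}$.
\end{proof}

List the pairs $(P,Y)=(\exp(\nu N^4),H^{\nu'})$ with $\nu,\nu'\in\mathcal N$, and fix one. Take $\Omega$ to be the set of generic typical $a$ for which it is the first pair with gaps at both $P$ and $Y$. Choosing $z$ large and $\epsilon$ small, we see that Theorem \ref{tMain} follows once we prove
\begin{equation}\label{eGoal}
\Pr\big(a\in\Omega,\ \dim\Sel_2J=4+r\big)=\pi(r)\Pr(a\in\Omega)+o(1).
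\end{equation}
Note that $\exp(N^3)\le P\le\exp(N^4)$. Take $E_{ij}$ to be the set of primes greater than $P$ dividing $a_i-a_j$, and $E$ to be the union of these six sets. Call a prime of $E$ \emph{small} if it is at most $Y$, and \emph{large} otherwise. There are $O(1)$ large primes. An \emph{edge} is a pair of indices in $\{1,2,3,4\}$, and a \emph{face} is a triple.

\subsection{A bilinear form}
Let $a\in\Omega$. For $\ell\in E_{ij}$, Lemma \ref{lNode} applies with $k=1$ and gives maps on $\LL_\ell^+$,
\begin{equation}\label{eTU}
t_\ell=v_\ell(x_i),\qquad u_\ell=[x_ix_j/\ell]+t_\ell\Big[f(a_i)\prod_{k\ne i,j}(a_i-a_k)\Big/\ell\Big].
\end{equation}
Define $\Sel^+$ by relaxing the local condition to $\LL_\ell^+$ at each $\ell\in E$. We have maps $t,u:\Sel^+\to\F_2^E$ with $\ker u=\Sel_2J$. Put
\[T=t(\Sel^+),\qquad\Sel^0=\ker t,\qquad\Sel^-=\ker t\cap\ker u.\]
Write $\one\in\F_2^E$ for the vector of ones. A \emph{star} is the indicator vector of $\bigcup_{j\ne i}E_{ij}$ for some $i$. The four stars sum to zero and span a space of dimension $3$. They are the images under $t$ of the Selmer classes of the points $(a_i,0)$. So the product $\tau$ of these four classes lies in $\Sel^-$.

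\begin{lemma}\label{lForm}
The formula $B_a(t(\xi),t')=u(\xi)\cdot t'$ defines a symmetric form on $T$ whose kernel contains the stars. We have $\one\in T$ and $B_a(t,t)=B_a(t,\one)$. Moreover,
\[\dim\Sel_2J=\dim\Sel^-+\dim\ker B_a,\qquad\mathrm{codim}\,T\le\dim\Sel^0.\]
\end{lemma}
\begin{proof}
In $\LL_\ell^+$, the unramified subgroup is $\ker t_\ell$ and the local image is $\ker u_\ell$. By (D2), the annihilator of $\LL_\ell^+$ is their intersection, and the Tate pairing on $\LL_\ell^+$ is $t_\ell u_\ell'+t_\ell'u_\ell$. By Poitou--Tate duality \cite[Theorem 2.3.4]{MR}, the image $\Lambda$ of $(t,u)$ is its own annihilator. In particular, $(0,u)\in\Lambda$ exactly when $u\in T^\perp$. This shows that $B_a$ is well defined and symmetric, that $\Sel_2J/\Sel^-\cong\ker B_a$, and that $\Sel^0/\Sel^-\cong T^\perp$.

Take $\xi\in\Sel^+$. The forms $Q_\xi$ and $Q_1$ have the same rank and determinant, and by (D3) they are isomorphic at all places outside $E$. By the product formula for Hasse invariants, $Q_\xi$ is nonsplit at an even number of $\ell\in E$. At $\ell\in E_{ij}$, it is the sum of $\langle x_iF'(a_i),x_jF'(a_j)\rangle$ and a unimodular form of odd rank. Both derivatives have valuation $1$, and their ratio is $-1$ modulo $\ell$. If $t_\ell=1$, the whole form is unimodular and hence split. If $t_\ell=0$, Springer's theorem shows that it is split exactly when $u_\ell=0$. Hence
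\[(t+\one)\cdot u=0\quad\text{for all }(t,u)\in\Lambda.\]
The case $t=0$ gives $\one\in T$, and the general case gives $B_a(t,t)=B_a(t,\one)$.
\end{proof}

\subsection{Cells}
For a face $\Delta$, take $s_\Delta(a)$ to be the array of symbols $s_{\ell p}=[p/\ell]$, where $\ell,p\in E$ lie on different edges of $\Delta$. We index the primes on an edge by their position in increasing order.

Take $\A_\Delta$ to be the space of symmetric arrays $s$ of this size such that, for each $\ell$, the sums of $s_{\ell p}$ over the two edges of $\Delta$ not containing $\ell$ are equal. Call this common value $\rho_\ell$. The sum of $\rho_\ell$ over an edge is the same for all three edges, and we call it $\sigma(s)$. Take $\A_\Delta^{\rm lg}$ to be the subspace of arrays supported on pairs of large primes. For $s\in\A_\Delta$, define a symmetric form on $\F_2^E$ by
\[M_s(t,t')=\sum_{\ell,p}s_{\ell p}t_pt'_\ell+\sum_\ell\rho_\ell t_\ell t'_\ell.\]
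For a tuple $s=(s_\Delta)_\Delta$, put $M_s=\sum_\Delta M_{s_\Delta}$. If $s\in\A_\Delta$ and $c\in\F_2^E$ takes a constant value $c_e$ on each edge $e$, then
\begin{equation}\label{eConstVec}
M_s(c,t)=\Big(\sum_{e\subset\Delta}c_e\Big)\sum_\ell\rho_\ell t_\ell.
\end{equation}
So the stars lie in $\ker M_s$, and we have $M_s(t,t)=M_s(t,\one)$ and $M_s(\one,\one)=\sigma(s)$.

Take $\mathcal U$ to be the group of classes in $K^\times/K^{\times2}$ with even valuation outside $\T$ and the primes over $p\le z$. It has order $O(1)$. For every other prime $\q$, fix $\alpha_\q\in K^\times$ with odd valuation at $\q$ and even valuation outside $\T\cup\{\q\}$. Write $\alpha(\dd)=\prod_{\q\in\dd}\alpha_\q$ and $\Nm\dd=\prod_{\q\in\dd}\Nm\q$. By (D1) and Lemma \ref{lNode}, each element of $\Sel^+$ is uniquely of the form
\begin{equation}\label{eParam}
x_i=\varepsilon_i\,\Nm\dd_i\prod_{j\ne i}e_{ij},\qquad\alpha=\beta\prod_i\alpha(\dd_i).
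\end{equation}
Here $\beta\in\mathcal U$, $\dd_i\subseteq S_i$, $\varepsilon_i$ is a squarefree integer with no prime factor above $z$, and $e_{ij}=e_{ji}$ is a product of distinct primes $p>z$ dividing $a_i-a_j$.

A \emph{cylinder} is a set defined by conditions that each involve at most two variables. Take $\mathcal X$ to be the set of $a$ for which a prime $p>P$ divides some $a_i-a_j$ and another of the eleven numbers. The proof of Lemma \ref{lTyp} gives $\Pr(\mathcal X)\lesssim1/P$.

\begin{lemma}\label{lCells}
There is a partition of $\Omega$ into at most $P^{7\eta}$ \emph{cells}, each of which is a cylinder with $\mathcal X$ removed, such that the following hold.
\begin{enumerate}
\item[(i)] The following are constant on a cell: the signed parts $c_{ij}$ of the $a_i-a_j$ composed of primes at most $P$; the numbers of small and large primes on each edge; the values $\ell\bmod4$ and $[c_{ij}/\ell]$ for $\ell\in E$; the space $T$; and the dimensions of $\Sel^0$ and $\Sel^-$.
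\item[(ii)] If $a,a'$ lie in one cell, then $s_\Delta:=s_\Delta(a)-s_\Delta(a')\in\A_\Delta$ and $B_a=B_{a'}+M_s|_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
First record the $c_{ij}$, for which there are $O(P^{6\eta})$ choices. Call a place \emph{fixed} if it is infinite, is at most $z$, lies under $\T$, or divides some $c_{ij}$. There are $O(N)$ fixed places. Next record the following, indexing the primes in each $S_i$ and $E_{ij}$ by position:
\begin{itemize}
\item the ordering of the real roots, the residues of $a$ required by Lemma \ref{lConst} for $p\le z$, and which of the finitely many gap conditions hold on each edge;
\item the size of each $S_i$, and the numbers of small and large primes in each $E_{ij}$;
\item the square classes, at and above the fixed places, of all $f(a_i)$, all $\ell\in E$, and all $\Nm\q$ and $\alpha_\q$ with $\q\in\bigcup S_i$;
\item at each $\q\in S_i$, the square classes of $-1$, the fixed primes, the elements of $\mathcal U$, $f(a_i)$, $f'(a_i)$, the norms of the primes in $S_i$, the primes in $\bigcup_jE_{ij}$, and the $\alpha_{\q'}$ with $\q'\in\bigcup_jS_j$;
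\item at each $\ell\in E_{ij}$, the square classes of $-1$, the fixed primes, $f(a_i)$, and the norms of the primes in $S_i\cup S_j$.
\end{itemize}
There are $\exp(O(N^2))$ possible records. Given the $c_{ij}$, each recorded item depends on at most two variables. Outside $\mathcal X$, so does each condition defining $\Omega$.

For the parameters in \eqref{eParam}, membership in $\Sel^+$ is a system of linear equations. These express that the norm is a square and that the local conditions hold at the fixed places and under the $S_i$. By (D1) and Lemmas \ref{lConst} and \ref{lNode}, the record determines these equations. It also determines every term of \eqref{eTU} except the symbols $[p/\ell]$ with $p\in E$ on an edge adjacent to that of $\ell$. Those symbols do not occur when $t=0$. This gives (i).

The differences $s_\Delta$ are symmetric by quadratic reciprocity. They have equal row sums because $a_i-a_k\equiv a_j-a_k\bmod\ell$ for $\ell\in E_{ij}$. Substituting \eqref{eParam} into \eqref{eTU} now gives (ii).
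\end{proof}

\section{The strict Selmer group}\label{sStrict}
Call $a\in\Omega$ \emph{good} if $\dim\Sel^-=1$ and $\dim\Sel^0\le N^{1/2}$. This depends only on the cell of $a$.

\begin{proposition}\label{pGood}
The probability that $a$ lies in $\Omega$ and is not good is $o(1)$.
\end{proposition}

For $a\in\Omega$, an element of $\Sel^0$ has parameters \eqref{eParam} in which each $e_{ij}$ is at most $\exp(N^5)$ and has no prime factor above $P$. For any $a\in I^4$, call a tuple of parameters with this property a \emph{candidate}.

Take $O_j\subseteq S_j$ to be the set of primes at which $a_j-\theta$ has odd valuation. This is the parameter $\dd_j$ of $\tau$, so $\tau\ne1$ on $\Omega$. Call $j$ \emph{active} for a candidate if both $\dd_j$ and the symmetric difference $\dd_j\triangle O_j$ contain a prime greater than $P_*$. The least such primes in these two sets are the \emph{witnesses} of $j$.

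\subsection{Sieve estimates}
We use two standard estimates. First, let $\mathcal P$ be a set of middle primes of degree one, and let $Q\le H^{1/2}$ be coprime to them. By the upper bound sieve, the number of $b\in I$ in a given class modulo $Q$ with $b-\theta$ divisible by no member of $\mathcal P$ is
\begin{equation}\label{eSieve}
\ll\frac HQ\exp\Big(-\sum_{\q\in\mathcal P}\frac1{\Nm\q}\Big).
\end{equation}
The same holds for rational primes, with an integer in place of $\theta$. Second, if $d$ is a nonsquare integer, then $\sum\leg dq/q\le O(1)$ over any interval of primes with $\log q\ge(\log4|d|)^{1.1}$. This follows from \cite[Theorem 5.27]{IK}, since an exceptional zero contributes negatively.

\begin{lemma}\label{lInactive}
Outside a set of probability $o(1)$, if $a\in\Omega$, then $1$ and $\tau$ are the only elements of $\Sel^-$ with no active index.
\end{lemma}
\begin{proof}
Take such an element. Multiplying by $\tau$, we may assume that $\dd_4$ has no prime above $P_*$. By Lemma \ref{lNode}, $\gamma=x_4\alpha$ is then a square at every middle prime of $S_4$.

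Suppose $\gamma\in dK^{\times2}$ for a squarefree integer $d$. Then no $\dd_j$ contains a prime above $P_*$, since $\gamma$ would have odd valuation at that prime and at no other prime over the same rational prime. Taking norms shows that $dx_1x_2x_3$ is a square, so $|d|\le\exp(N^{21})$. Whether or not such a $d$ exists, (4) now shows that, if $\gamma$ is a nonsquare, the middle primes of degree one with $\leg\gamma\q=-1$ have reciprocal sum at least $N/3$.

We bound the probability that a nonsquare $\gamma$ occurs. Fix $a_1,a_2,a_3$. There are $2^{O(\log^2N)}$ choices for $\beta$, $\varepsilon_4$ and the inactive $\dd_1,\dd_2,\dd_3$. A choice of $\dd_4,e_{14},e_{24},e_{34}$ then determines $\gamma$ and puts $a_4$ in one class modulo $Q=e_{14}e_{24}e_{34}\Nm\dd_4\le\exp(N^{21})$. The sum of $1/Q$ over these choices is at most $\prod_{p\le P_*}(1+(n+3)/p)=N^{O(1)}$. By \eqref{eSieve}, the probability is at most $2^{O(\log^2N)}e^{-N/3}=o(1)$.

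So we may assume $x_4\alpha$ is a square. Then no $\dd_j$ has a prime above $P_*$, and the same argument at the other indices lets us assume that every $x_i\alpha$ is a square. As $n$ is odd, all five components then equal $\Nm\alpha$ modulo squares. The norm condition makes this class trivial.
\end{proof}

\begin{lemma}\label{lRank}
Put $k=\lceil(\log N)^3\rceil$. With probability $1-o(1)$, there are $k$ middle primes in $S_1$ such that, for each nonempty subset $\dd$ of them, some middle prime $\ell\mid a_1-a_2$ has $\leg{\Nm\dd}\ell=-1$.
\end{lemma}
\begin{proof}
By Tur\'an's estimate, $S_1$ almost always contains $k$ middle primes below $\exp(\sqrt{\log H})$. Fix $a_1$ and these primes. For each $\dd$, the middle primes $\ell>\exp((\log H)^{2/3})$ with $\leg{\Nm\dd}\ell=-1$ have reciprocal sum at least $N/10$. By \eqref{eSieve}, the probability of failure over $a_2$ is $O(2^ke^{-N/10})$.
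\end{proof}

\subsection{A bilinear estimate}
Fix a nonempty $\Gamma\subseteq\{1,2,3,4\}$. In this subsection, $a$ ranges over all tuples for which the four sets $S_i$ are typical, and $\xi$ over the candidates whose set of active indices is $\Gamma$. Take $\mathcal Q_i$ to be empty if $\Gamma=\{i\}$, and otherwise to be the set of middle primes in $S_i$ that are not witnesses. It depends only on $(a_i,\dd_i)$. Put $\mathcal Q=\bigsqcup_i\mathcal Q_i$. For $\q\in\mathcal Q_i$, put $t=1$ if $\q\in\dd_i$ and $t=0$ otherwise, and define
\[\psi_\q=\leg{x_i\beta\alpha(\dd_i)f'(a_i)^t}\q\prod_{j\ne i}\leg{\alpha(\dd_j)(\theta-a_j)^t}\q.\]
If $a\in\Omega$ and $\xi\in\Sel^0$, then Lemma \ref{lNode} gives $\psi_\q=1$.

\begin{lemma}\label{lBilinear}
Let $W=1$ or, if $|\Gamma|=4$, let $W(a,\xi)\in[0,1]$ be any function independent of $a_3,a_4,\dd_3,\dd_4$. Then
\[\sum_a\sum_\xi W\prod_{\q\in\mathcal Q}\frac{1+\psi_\q}2=\sum_a\sum_\xi W\,2^{-|\mathcal Q|}+o(H^4).\]
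\end{lemma}
\begin{proof}
Expand the product as a sum over subsets $\bb_i\subseteq\mathcal Q_i$. Consider the terms where $i$ is the least index with $\bb_i\ne\emptyset$, and take $\fl$ to be the largest prime in $\bb_i$. Choose $j\in\Gamma$ different from $i$, with $\{i,j\}\neq\{1,2\}$ if $|\Gamma|=4$.

Fix $\beta$, all the $\varepsilon$'s and $e$'s, and the class of $a$ modulo the product of the $e$'s. There are $\exp(O(N^5))$ choices. Also fix $(a_k,\dd_k,\bb_k)$ for $k\ne i,j$, the sets $\bb_j$ and $\bb_i\setminus\{\fl\}$, and the value of $t$ at each member of $\bb_i$ and $\bb_j$. The summand is now a function of $(a_i,\dd_i,\fl)$, times a function $w(a_j,\dd_j)$, times $\leg\gamma\fl$. Both functions are bounded by $1$, and $\gamma=\alpha(\dd_j)(\theta-a_j)^t$ with $t$ the value at $\fl$.

Given $\fl$, there are $\lesssim H/\Nm\bb_i$ pairs $(a_i,\dd_i)$, and we sum over them trivially. There are $\lesssim X:=H/\Nm\bb_j$ pairs $(a_j,\dd_j)$. We claim that
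\begin{equation}\label{eMS}
\sum_{\substack{\fl\text{ middle}\\ \deg\fl=1}}\frac1{\Nm\fl}\bigg|\sum_{a_j,\dd_j}w(a_j,\dd_j)\leg\gamma\fl\bigg|^2\lesssim X^2\exp(-N^8).
\end{equation}
Expand the square. The element $\gamma$ has odd valuation at one of the witnesses, which lies over a prime $p>P_*$ not dividing $\Nm\bb_j$. So $\lesssim X/P_*$ of the second pairs $(a_j',\dd_j')$ have $p\mid f(a_j')$. For every other second pair, $\gamma\gamma'$ has odd valuation at this witness and at no other prime over $p$. Hence $\gamma\gamma'\notin\Q^\times K^{\times2}$. We have $\leg\gamma\fl\leg{\gamma'}\fl=\leg{\gamma\gamma'}\fl$ for all but $O(N)$ primes $\fl$, so (4) and partial summation give \eqref{eMS}.

Apply the Cauchy--Schwarz inequality in $\fl$ and sum over the fixed data. The sum of $1/\Nm\bb$ over sets $\bb$ of middle primes is $\lesssim1$, so the total is at most $H^4\exp(O(N^5)-N^8/2)$.
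\end{proof}

\begin{proof}[Proof of Proposition \ref{pGood}]
The left side of Lemma \ref{lBilinear} has nonnegative terms, so it bounds the weighted number of pairs $a\in\Omega$, $\xi\in\Sel^0$ with active set $\Gamma$. The number of choices of the $e_{ij}$ has mean $(\log P)^{O(1)}=N^{O(1)}$.

If $|\Gamma|\le3$, there are at most $2^{|\Gamma|N+o(N)}$ choices of the $\dd_i$, while $|\mathcal Q|\ge(|\Gamma|+1)N-o(N)$. So the expected number of such elements of $\Sel^0$ is $o(1)$. If $|\Gamma|=4$, then $|\mathcal Q|\ge\sum|S_i|-O(\log^2N)$, so the expected number is $2^{O(\log^2N)}$. There are also only $2^{O(\log^2N)}$ candidates with no active index. Markov's inequality gives the bound on $\dim\Sel^0$.

For $|\Gamma|=4$, now take $W$ to be the indicator of the following event: the conclusion of Lemma \ref{lRank} holds, and every middle $\ell\mid a_1-a_2$ satisfies $\ell\nmid f(a_1)$ and $\leg{x_1x_2}\ell=1$. Of the $2^k$ ways to alter $\dd_1$ at the primes from Lemma \ref{lRank}, at most one has $W=1$. So the expected number of elements with $W=1$ is at most $2^{O(\log^2N)-k}+o(1)=o(1)$. By \eqref{eTU}, every element of $\Sel^-$ has $W=1$ when the conclusion of Lemma \ref{lRank} holds. Thus $\Sel^-$ almost never has an element with an active index, and Lemma \ref{lInactive} finishes the proof.
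\end{proof}

\section{Character sums}\label{sChar}
In this section we work on one face, say $\{1,2,3\}$. For each of its edges, we consider pairs $(a_i,a_j)$ with
\[a_i-a_j=c\,\ell_1\cdots\ell_m\,p_1\cdots p_k,\qquad P<\ell_1<\dots<\ell_m,\quad\ell_1\cdots\ell_m\le Y^\eta,\quad Y<p_1<\dots<p_k.\]
A \emph{shape} prescribes, for each edge, the nonzero integer $c$ with $|c|\le P^\eta$, the numbers $1\le m\le2N$ and $k$, and the residues of the primes modulo $4$. Having fixed a shape, we name the primes by their positions. Inverting a Legendre symbol between two of them changes it by a constant sign. A \emph{row symbol} is a symbol $\leg{a_i-a_{i'}}\ell$, where $\ell$ is a small prime on an edge $ij$ and $i'$ is the third index. We consider three types of functions $\chi(a_1,a_2,a_3)$.
\begin{enumerate}
\item[I.] A product of Legendre symbols over a set of unordered pairs of primes on different edges, never both large. We require that some small prime is paired with some, but not all, of the large primes on another edge.
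\item[II.] A nonempty product of distinct row symbols and of Legendre symbols for distinct unordered pairs of small primes on different edges.
\item[III.] The Jacobi symbol $\leg{a_1-a_2}{n_{13}}$, where $n_{13}$ is the product of the small and large primes on the edge $13$.
\end{enumerate}

\begin{proposition}\label{pChar}
Let $\chi$ be of one of these types. Let $U_{ij}:I^2\to[-1,1]$ be arbitrary functions supported on pairs of the given shape. Then
\[S:=\sum_{a\in I^3}U_{12}(a_1,a_2)U_{13}(a_1,a_3)U_{23}(a_2,a_3)\chi(a)\ll H^3P^{-1/200}.\]
\end{proposition}

The next lemma explains why these three types suffice.

\begin{lemma}\label{lTypes}
Fix a cell and a point $a'$ in it. Let $\phi$ be a nonzero linear form on $\A_\Delta$ that vanishes on $\A_\Delta^{\rm lg}$ or equals $\sigma$. On the cell, $(-1)^{\phi(s_\Delta(a)-s_\Delta(a'))}$ is a constant sign times a function of type I, II or III.
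\end{lemma}
\begin{proof}
The form $\sigma$ gives type III. A form vanishing on $\A^{\rm lg}_\Delta$ is a sum of coordinates $s_{\ell p}$ with $\ell$ small. Suppose the corresponding product is not of type I. Then each small $\ell$ is paired with all or none of the large primes on each other edge. The sum of $s_{\ell p}$ over the large primes on an edge is $\rho_\ell$ plus the sum over the small ones. So $\phi$ is a nonempty sum of forms $\rho_\ell$ and coordinates indexed by two small primes. By Lemma \ref{lCells}(i), this gives type II.
\end{proof}

\subsection{Products of two large primes}
\begin{lemma}\label{lTwo}
There is a set $\mathcal B$ of $\lesssim P^{1/2}$ primes with the following property. Let $\chi_1,\chi_2$ be real characters modulo $Q\le Y^{6\eta}$ such that the conductor of $\chi_1\chi_2$ has a prime factor $\ell\notin\mathcal B$. Then, for all $Z\le2H$, $b\in\Z$ and $\vartheta\in\mathbb R$,
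\[\sum_{\substack{p_1,p_2>Y,\ p_1p_2\le Z\\p_1p_2\equiv b\bmod Q}}\chi_1(p_1)\chi_2(p_2)e(\vartheta p_1p_2)\lesssim\frac ZQP^{-1/4}.\]
\end{lemma}
\begin{proof}
For a primitive character $\psi$ of conductor at most $Y^{1/4}$, put
\[\mathcal D(\psi,t)=\sum_{Y<p\le2H}\psi(p)p^{-1-it},\qquad\mu(\psi)=\int_{|t|\le Y^{1/2}}|\mathcal D(\psi,t)|^2\,dt.\]
Gallagher's hybrid large sieve \cite{Ga} gives $\sum_\psi\mu(\psi)\ll\sum_p(p+Y)p^{-2}\ll1$. Take $\mathcal B$ to be the set of $\ell$ for which the characters of conductor divisible by $\ell$ contribute more than $P^{-1/2}$ to this sum. Then $|\mathcal B|\ll P^{1/2}\log H$.

We may assume $Z\ge Y^2$. Put $V=Y^{1/100}$, and choose a reduced fraction with $q\le Z/V$ and $|\vartheta-h/q|\le V/(qZ)$. Suppose $q>V$. After detecting the congruence by characters, Vinogradov's bilinear estimate \cite[Lemma 13.8]{IK} bounds the sum by
\[Z\big(Y^{-1}+q^{-1}+q/Z\big)^{1/2}(\log Z)^2\lesssim ZY^{-1/200},\]
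which suffices.

Suppose $q\le V$. Split $(0,Z]$ into $\lceil VP\rceil$ equal intervals $(Z_0,Z_1]$, and split the progression into $q$ classes $b'$ modulo $Qq$. Replacing the exponential by a constant on each piece costs $O(Z/(QP))$ in total. A piece is empty unless $b'$ is a unit. By Perron's formula, the remaining sum over a piece is
\[\frac1{2\pi\varphi(Qq)}\sum_{\psi\bmod Qq}\overline\psi(b')\int_{|t|\le Y^{1/2}}\mathcal D(\psi\chi_1,t)\mathcal D(\psi\chi_2,t)\frac{Z_1^{1+it}-Z_0^{1+it}}{1+it}\,dt+O(ZY^{-1/3}).\]
As $Qq<Y^{1/4}$, we may replace each character by the primitive one inducing it. For each $\psi$, one of $\psi\chi_1$ and $\psi\chi_2$ has conductor divisible by $\ell$. By Cauchy--Schwarz, the main term is $\lesssim P^{-1/4}(Z_1-Z_0)/(Qq)$. Summing over the pieces gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{pChar}}
For types I and II, first discard the triples in which a small prime lies on both $13$ and $23$, at a cost $\lesssim H^3/P$. The Cauchy--Schwarz inequality then bounds the square of the remaining sum by $O(H^2S')$, where
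\[S'=\sum_{a_1,a_2}\Big|\sum_{a_3}U_{13}U_{23}\chi\Big|^2\]
and the outer sum is over pairs of the given shape. We will show that $S'\lesssim H^4P^{-1/32}$. We regard the primes on $12$ as variables of the outer sum, and by positivity we may drop conditions on them.

Expanding the square gives variables $a_3,a_3'$ and five lists of small primes, on the edges $12,13,23,13',23'$. Let $M$ be the product of all their entries. There are $O(H^4/M)$ quadruples $(a_1,a_2,a_3,a_3')$ for which the product of each list divides the corresponding difference. The sum of $1/M$ over all lists is $\lesssim1$, and it is $\lesssim1/P$ over those in which a prime occurs twice. We discard the latter, and also the terms with $a_3=a_3'$.

\paragraph{Type I.}
Label the vertices so that a small prime $\ell$ on $13$ is paired with some but not all of the large primes on $12$. Let these range independently over the primes above $Y$, and number them so that $\ell$ is paired with $p_1$ and not with $p_2$. The lists with $\ell\in\mathcal B$ contribute $\lesssim H^4P^{-1/2}$, so assume $\ell\notin\mathcal B$.

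Fix $a_3,a_3'$, the lists, and the classes of $a_1,a_2$ modulo $Q=|c|M$, where $c$ belongs to the edge $12$. Put $X=H/Q$, and take $m_0$ to be the product of the list on $12$. The remaining sum is
\[\sum_{a_1,a_2}v_1(a_1)v_2(a_2)w(a_1-a_2),\qquad w(x)=\sum_{cm_0p_1\cdots p_k=x}\chi_1(p_1)\cdots\chi_k(p_k).\]
Here the $v_i$ are bounded by $1$ and supported on $O(X)$ integers, and $w$ is restricted to one class modulo $Q$ and to $|x|\le2H$. The $\chi_i$ are real characters modulo $M/m_0$, and $\ell$ divides the conductor of $\chi_1\chi_2$. Fixing $p_3,\dots,p_k$ and applying Lemma \ref{lTwo} gives $\sum_xw(x)e(\vartheta x)\lesssim XP^{-1/4}$ for all $\vartheta$. By Parseval's identity, the sum is $\lesssim X^2P^{-1/4}$. Summing over the fixed data gives $S'\lesssim H^4P^{-1/4}$.

\paragraph{Type II.}
Label the vertices so that a small prime $\ell$ on $12$ occurs in $\chi$. In the outer sum, let $\ell$ range over $(P,Y^\eta]$, keep the product of the rest of its list at most $Y^\eta$, and require of $a_1-a_2$ only that the product of the list divides it. Fix $a_3,a_3'$, all list entries other than $\ell$, and the classes of $a_1,a_2$ modulo the product $Q$ of those entries. With $X=H/Q$, the remaining sum is
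\[\sum_{\ell\nmid Q}\leg d\ell\sum_{b\bmod\ell}V_1(b,\ell)V_2(b,\ell)\psi_\ell(b),\qquad V_i(b,\ell)=\sum_{x\equiv b\bmod\ell}v_i(x).\]
The $v_i$ are as before and do not depend on $\ell$, and $d$ is the product of the primes paired with $\ell$. If the row symbol of $\ell$ occurs, then $\psi_\ell(b)=\leg{(b-a_3)(b-a_3')}\ell$. Otherwise $\psi_\ell=1$.

Put $V_i=\sum_xv_i(x)$. The large sieve gives $\sum_\ell\ell\sum_b|V_i(b,\ell)-V_i/\ell|^2\ll X^2$, and trivially $V_i(b,\ell)\ll X/\ell$. By Cauchy--Schwarz, our sum equals
\[V_1V_2\sum_{\ell\nmid Q}\leg d\ell\frac1{\ell^2}\sum_{b\bmod\ell}\psi_\ell(b)+O(X^2P^{-1/2}).\]
If the row symbol occurs, the sum over $b$ is $-1$ unless $\ell\mid a_3-a_3'$, so the main term is $\lesssim X^2/P$. Otherwise $d$ has a factor $\ell'$ from one of the lists, and the main term is $\ll X^2|\sum_\ell\leg d\ell/\ell|$. We may drop the condition $\ell\nmid Q$ at a cost $\lesssim X^2/P$. Now sum over $\ell'$ with weight $1/\ell'$. On dyadic ranges, apply the estimate \cite[Lemma 4]{HB1}
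\[\sum_{m\le Z_1}\sum_{m'\le Z_2}b_mb'_{m'}\leg m{m'}\ll Z_1Z_2\min(Z_1,Z_2)^{-1/32},\]
valid for bounded coefficients supported on odd integers. This gives $S'\lesssim H^4P^{-1/32}$.

\paragraph{Type III.}
Two applications of Cauchy--Schwarz give
\[|S|^4\ll H^7\sum_{a_1,a_1',a_3,a_3'}\Big|\sum_{x\in I}w(x)\Big|,\qquad w(x)=\prod_{i=1}^4\leg{b_i-x}{n_i}.\]
Here $b_i\in\{a_1,a_1'\}$, and the $n_i$ belong to the edges $13,13',1'3,1'3'$, all of the given shape. Outside a proportion $\lesssim1/P$ of $I^4$, the $n_i$ are pairwise coprime. Choose a small prime $\ell_i\mid n_i$.

Put $\|w\|=H^{-1}|\sum_{x\in I}w(x)|$. For $|w|\le1$ and $d\le2H/P$, van der Corput's inequality gives
\[\|w\|^2\ll P^{-1/2}+\max_{1\le h\le P^{1/2}}\|w(x)w(x+hd)\|.\]
Apply it four times, with $d=n_i/\ell_i$. For some shifts $d_i=h_in_i/\ell_i$ we obtain
\[\|w\|^{16}\ll P^{-1/2}+\Big\|\prod_{\omega\in\{0,1\}^4}w\Big(x+\sum_i\omega_id_i\Big)\Big\|.\]
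In this product, the symbols modulo $n_i/\ell_i$ cancel in pairs, except on a proportion $\lesssim1/P$ of $I$ where one vanishes. What remains has period $\ell_1\ell_2\ell_3\ell_4\le H^{1/2}$.

No $d_i$ is divisible by $\ell_1$. So $\prod_i(1+\zeta^{d_i})\ne0$ for a primitive $\ell_1$-th root of unity $\zeta\in\overline\F_2$, and some residue modulo $\ell_1$ occurs an odd number of times among the $\sum\omega_id_i$. By Weil's bound, the mean over a period is $O(\ell_1^{-1/2})$. Hence $\|w\|\lesssim P^{-1/32}$ and $S\lesssim H^3P^{-1/128}$.

Since $P\ge\exp(N^3)$, the proposition follows in all three cases.\qed

\section{Random matrices on a tetrahedron}\label{sMatrix}
Define $\Phi(k)=1_{k=r}-2\pi(r)1_{k\equiv r\bmod2}$.

\begin{proposition}\label{pMatrix}
Suppose each $E_{ij}$ has $N+o(N)$ elements, and that $T\subseteq\F_2^E$ has codimension $o(N)$ and contains $\one$ and the stars. Let $B$ be a symmetric form on $T$ with the stars in its kernel and $B(t,t)=B(t,\one)$. Choose $s_\Delta\in\A_\Delta$ independently and uniformly. Then, uniformly over functions $\phi_\Delta:\A_\Delta\to[-1,1]$,
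\[\E\Big[\Phi\big(\dim\ker(B+M_s|_T)-3\big)\prod_\Delta\phi_\Delta(s_\Delta)\Big]=o(1).\]
\end{proposition}

The proof rests on an inequality for symplectic spaces. Two distinct edges are adjacent if they lie in a common face. Given subspaces $U_e$ indexed by the edges, take $U_e'$ to be the sum of the $U_{e'}$ with $e'$ adjacent to $e$ in the face $123$. Take $U''_e$ to be the corresponding sum for the other three faces.

\begin{lemma}\label{lSymp}
If six subspaces $U_e$ span a symplectic space of dimension $2j>0$, then
\[\sum_e\dim(U_e\cap U_e'^\perp)+\sum_e\dim(U_e\cap U_e''^\perp)\le12j-1.\]
\end{lemma}
\begin{proof}
Two orthogonal subspaces have total dimension at most $2j$. So three pairwise orthogonal subspaces have total dimension at most $3j$, with equality only if they are all the same Lagrangian. This applies to the spaces $U_e\cap U_e'^\perp$ for $e=12,13,23$, and to the spaces $U_e\cap U_e''^\perp$ for $e=14,24,34$.

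The other six terms are the dimensions of $U_e\cap U_e''^\perp$ and $U_{e'}$ for $(e,e')=(12,14)$, $(23,24)$, $(13,34)$. These are three orthogonal pairs, so the whole sum is at most $12j$.

Suppose equality holds. The first triple then forces $U_{12}=U_{13}=U_{23}$ to be a Lagrangian, and the second does the same for $U_{14}=U_{24}=U_{34}$. Equality for the pairs forces these two Lagrangians to coincide. Then the $U_e$ do not span.
\end{proof}

\begin{lemma}\label{lAlt}
Let $V=\bigoplus_eV_e$ with $\dim V_e=N+o(N)$, let $W\subseteq V$ have codimension $o(N)$, and let $B$ be alternating on $W$. For each pair of adjacent edges, choose an independent uniform pairing $V_e\times V_{e'}\to\F_2$, viewed as an alternating form on $V$. Take $M'$ to be the sum of the forms from the face $123$, and $M''$ the sum of the others. Then, uniformly over functions $\phi',\phi''$ bounded by $1$,
\[\E\big[\Phi\big(\dim\ker(B+M'+M'')|_W\big)\,\phi'(M')\phi''(M'')\big]=o(1).\]
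\end{lemma}
\begin{proof}
We may assume $\phi',\phi''\ge0$. Put $d=\dim W=6N+o(N)$, and fix an integer $\kappa\ge0$. For any alternating form $A$ on $W$,
\[(\#\ker A)^\kappa=\sum_{Z\in\wedge^2W}c_Z(-1)^{A(Z)},\qquad c_Z=2^{-\kappa d}\,\#\Big\{(x,y)\in W^{2\kappa}:\sum_ix_i\wedge y_i=Z\Big\}.\]
The coefficient $c_0$ is the $\kappa$-th moment for a uniform alternating form. It tends to $m_\kappa=\prod_{i=1}^\kappa(1+2^i)$, and $m_\kappa=\sum2\pi(k)2^{\kappa k}$ with $k$ running over either parity class \cite{HB2,PR}.

Suppose $Z$ has rank $2j$. Then $c_Z=0$ for $j>\kappa$. Otherwise, any $x_i,y_i$ counted by $c_Z$ span a space of dimension at most $\kappa+j$, because the standard symplectic form has rank $2j$ on the image of $(x,y):W^*\to\F_2^{2\kappa}$. This span contains the $2j$-dimensional support of $Z$. Hence $c_Z\ll2^{-jd}$.

Write $Z',Z''$ for the components of $Z$ detected by $M',M''$. We claim that, for $j\ge1$,
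\begin{equation}\label{eFourier}
\sum_{\substack{Z\in\wedge^2V\\\mathrm{rank}\,Z=2j}}|\widehat{\phi'}(Z')\widehat{\phi''}(Z'')|\le2^{(6j-1/2)N+o(N)}.
\end{equation}
Each such $Z$ is the pullback of the standard symplectic form along a surjection $h:V^*\to\F_2^{2j}$. Fix the images $U_e=h(V_e^*)$, for which there are $O(1)$ choices. Then $Z'$ determines the kernel of the surjection
\[V_e^*\to U_e/(U_e\cap U_e'^\perp),\]
and so determines this map up to $O(1)$ choices. Thus the fibers of $h\mapsto Z'$ have size at most $2^{k'N+o(N)}$, where $k'=\sum_e\dim(U_e\cap U_e'^\perp)$. The same holds for $Z''$ with the corresponding $k''$. By Cauchy--Schwarz and Parseval, the sum over $h$ is at most $2^{(k'+k'')N/2+o(N)}$. Lemma \ref{lSymp} gives \eqref{eFourier}.

Define a measure by $\nu(k)=\E[\phi'\phi''1_{\dim\ker=k}]$. It is supported on $k\equiv d\bmod2$, and we have shown that
\[\sum_k\nu(k)2^{\kappa k}=m_\kappa\,\E\phi'\,\E\phi''+o(1)\quad\text{for every }\kappa.\]
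These moments determine a measure on a parity class. Indeed, the entire function $\prod_{k\ne k_0}(1-x/2^k)$, with $k$ running over that class, has Taylor coefficients $2^{-\kappa^2+O(\kappa)}$ in absolute value, while $m_\kappa=2^{\kappa^2/2+O(\kappa)}$. So it can be integrated term by term to recover the mass at $k_0$. By the method of moments, $\nu(k)=2\pi(k)\E\phi'\,\E\phi''+o(1)$ for $k\equiv d\bmod2$, which gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pMatrix}]
Take $C\subseteq T$ to be the subspace of vectors constant on each edge. A vector $c\in C$ outside the span of the stars has odd sum over the edges of some face $\Delta$. An $\F_2$-matrix with prescribed row and column sums exists whenever the two totals agree. So the vector $(\rho_\ell)$ attached to $s_\Delta$ is uniform in a subspace of codimension $2$ of the vectors supported on $\Delta$. By \eqref{eConstVec}, $c$ lies in the kernel of $A:=B+M_s|_T$ with probability at most $2^{-3N+o(N)}$.

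Now condition on all the row sums. This determines $A$ on $C\times T$, and we may assume that $\dim(C\cap\ker A)=3$. Take $T'$ to be the orthogonal complement of $C$ in $T$, and put $W=T'/(T'\cap C)$. As $\one\in C$, the form $A$ induces an alternating form on $W$. The orthogonal complement of $T'$ is $C+\ker A$, so the kernel on $W$ has dimension $\dim\ker A-3$.

Take $V_e$ to be $\F_2^{E_e}$ modulo the constant vectors. Then $W$ embeds in $\bigoplus V_e$ with codimension $o(N)$. The arrays in $\A_\Delta$ with zero row sums are exactly the triples of pairings between the three spaces $V_e$ with $e\subset\Delta$. So Lemma \ref{lAlt} applies, with $\phi'$ coming from the face $123$ and $\phi''$ from the other three.
\end{proof}

\section{Proof of Theorem \ref{tMain}}\label{sProof}
We must prove \eqref{eGoal}. By Proposition \ref{pGood}, we may replace $\Omega$ by the union $\Omega'$ of its good cells. There Lemma \ref{lForm} gives $\mathrm{codim}\,T\le N^{1/2}$ and
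\[\dim\Sel_2J-4=k(a):=\dim\ker B_a-3.\]
By the definition of $\Phi$, it suffices to prove
\begin{equation}\label{eTwo}
\sum_{a\in\Omega'}(-1)^{k(a)}=o(H^4)\qquad\text{and}\qquad\sum_{a\in\Omega'}\Phi(k(a))=o(H^4).
\end{equation}

\paragraph{Parity.}
A symmetric form over $\F_2$ with $B(t,t)=B(t,\one)$ has rank congruent to $B(\one,\one)$. To see this, write the form as an orthogonal sum of its kernel, hyperbolic planes and lines. By Lemma \ref{lCells}, on a cell with base point $a'$ we therefore have
\[k(a)\equiv k(a')+\sum_\Delta\sigma\big(s_\Delta(a)-s_\Delta(a')\big)\pmod2.\]
By Lemma \ref{lTypes}, $(-1)^{k(a)}$ is a constant times a product of four functions of type III, one for each face. Fix $a_4$. Three of these functions, and all the conditions defining the cylinder, now involve at most two of $a_1,a_2,a_3$. By Proposition \ref{pChar} and the bound for $\mathcal X$, the sum over the cell is $O(H^4P^{-1/200})$. There are at most $P^{7\eta}$ cells, so the first estimate in \eqref{eTwo} follows.

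\paragraph{Removing the large primes.}
For each possible set of numbers of small and large primes on the edges of a face, fix a linear projection $\pr$ from the space of all arrays onto $\A_\Delta^{\rm lg}$. Put $b_\Delta(a)=\pr(s_\Delta(a))$, viewed as an array indexed by the large primes. It depends only on the three variables of $\Delta$, and it takes $O(1)$ values. We extend it arbitrarily to triples where it is undefined.

For each possible value $b=(b_\Delta)_\Delta$, define
\[G_b(a)=\Phi\big(\dim\ker(B_a+M_{b-b(a)}|_T)-3\big)\]
if $a\in\Omega'$ and its numbers of large primes match those of $b$, and $G_b(a)=0$ otherwise. Then
\[\sum_{a\in\Omega'}\Phi(k(a))=\sum_b\sum_{a\in I^4}G_b(a)\prod_\Delta1_{b_\Delta(a)=b_\Delta}.\]
Each indicator omits one variable. Four applications of Cauchy--Schwarz give
\begin{equation}\label{eBox}
\Big|\E_a\,G_b(a)\prod_\Delta1_{b_\Delta(a)=b_\Delta}\Big|^{16}\le\E\prod_{\omega\in\{0,1\}^4}G_b(a^\omega).
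\end{equation}
On the right, the eight variables $a_i^0,a_i^1$ range independently over $I$, and $a^\omega=(a_i^{\omega_i})_i$. It remains to show that the right side is $o(1)$.

\paragraph{Passing to the random model.}
Partition the support of the product in \eqref{eBox} according to the cells of the sixteen tuples $a^\omega$. This gives at most $P^{112\eta}$ pieces. Each is a cylinder in $I^8$ with a set of density $\lesssim1/P$ removed.

Fix a piece and a base point in it. The sixteen tuples have $32$ faces in total, each shared by two tuples. For each face $\Delta$, take $s'_\Delta$ to be the image under $1-\pr$ of the difference between $s_\Delta$ and its value at the base point. By Lemma \ref{lCells}, $s'_\Delta$ lies in the complement $\A'_\Delta=\A_\Delta\cap\ker\pr$ of $\A_\Delta^{\rm lg}$. The same lemma shows that, on the piece,
\[G_b(a^\omega)=\Phi\big(\dim\ker(B^\omega+M_{s'}|_{T^\omega})-3\big).\]
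Here $s'$ consists of the four arrays on the faces of $a^\omega$, and $(T^\omega,B^\omega)$ is constant on the piece and satisfies the hypotheses of Proposition \ref{pMatrix}.

Take a nontrivial character of $\prod_\Delta\A'_\Delta$, and choose a face where it is nontrivial. By Lemma \ref{lTypes}, the factor from this face has type I or II. Fix the five variables outside it. Every other face shares at most two variables with it, so Proposition \ref{pChar} bounds the sum of the character over the piece by $O(H^8P^{-1/200})$. There are $\exp(O(N^2))$ characters. By Fourier inversion, we may replace the $32$ arrays on every piece by independent uniform elements of the $\A'_\Delta$. The total error in \eqref{eBox} is $\lesssim P^{112\eta-1/200}$, which is $o(1)$.

In this model, condition on the $28$ arrays that do not belong to $a^{(0,0,0,0)}$. Every other tuple shares at most one face with this one. So the product of the other fifteen factors has the form $\prod_\Delta\phi_\Delta(s'_\Delta)$ over the four remaining faces, with $|\phi_\Delta|\le1$. The uniform measure on $\A'_\Delta$ has density at most $\#\A_\Delta^{\rm lg}=O(1)$ with respect to that on $\A_\Delta$. By Proposition \ref{pMatrix}, the conditional expectation is $o(1)$, uniformly over the pieces. This proves the second estimate in \eqref{eTwo}, and with it Theorem \ref{tMain}.\qed

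\begin{proof}[Proof of Corollary \ref{cor}]
For irreducible $f$, the rank of $J(\Q)$ is at most $\dim\Sel_2J-4$. We have $\pi(0)>0.2097$ and $\pi(0)+\pi(1)>0.6291$, which gives the claims about ranks.

The geometric monodromy group of the family contains the level $2$ congruence subgroup of $\mathrm{Sp}_{2g}(\Z)$ \cite{AC}. By Hilbert's irreducibility theorem, the Jacobians with a rational point of a given order $m>2$ therefore have density zero. Outside a set of arbitrarily small density, the curve has two odd primes of good reduction below a fixed bound, and these bound the order of the torsion subgroup. So $J(\Q)_{\rm tors}=J(\Q)[2]$ for almost all $(a,f)$. If the rank is also zero, every rational point is a Weierstrass point, and there are five of these.
\end{proof}

\end{document}
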